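\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\title{Chiral random matrix statistics at fixed band width\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest eigenvalues of a Dirac operator with spontaneously broken chiral symmetry are expected to follow chiral random matrix theory. Existing proofs of such spectral statistics require a range of the couplings, or a number of internal states, that grows with the system. We prove the statement for a model in which both are fixed. The model is the Gaussian chiral band matrix on a torus of dimension $d\geq3$, with exponentially decaying variances and $n\geq2$ dynamical quark flavors. For every band width, each limit of the microscopic spectrum is the Bessel process of index $n$ up to one overall scale, the chiral condensate. The condensate is almost surely positive above an explicit band width of order one. Ratios of the smallest eigenvalues then converge to those of the chiral unitary ensemble. We also obtain the Leutwyler--Smilga partition function for $n$ flavors. We do not prove that the overall scale is deterministic.
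\end{abstract}

\section{Introduction}\label{sec1}

Random matrix theory is used to describe the spectra of disordered conductors, chaotic quantum systems and the Dirac operator of quantum chromodynamics (QCD). The systems themselves are local, while the solvable ensembles couple every state to every other. In QCD the connection is the conjecture of Shuryak and Verbaarschot \cite{SV,VZ}. If chiral symmetry is spontaneously broken, the Dirac eigenvalues of the order of the inverse volume should be distributed as in a chiral Gaussian ensemble. The only parameter should be the chiral condensate, which fixes the mean density \cite{BC}.

The random matrix side of this conjecture is well understood. The microscopic correlations are given by Bessel kernels \cite{VZ,For,DN} and do not depend on the matrix potential \cite{ADMN}. The averages of ratios of characteristic polynomials are determinants of Bessel functions, and Kieburg showed that they are also Pfaffians \cite{Kie}. With fermionic flavors only, they reproduce the partition function of Leutwyler and Smilga \cite{LS}. The connection to a local theory has been derived from chiral perturbation theory \cite{DOTV,BA}, where the effective Lagrangian is an assumption.

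Band matrices are the standard setting for a rigorous treatment of locality. Wigner--Dyson statistics are now known when the band width is much larger than $L^{1/2}$ in one dimension \cite{YY}, and when it is at least a small power of the linear size $L$ in higher dimensions \cite{DYYY2,DYYY3}. Much less is known if the width stays fixed. The averaged density of states has been controlled \cite{DPS}. Long-range order has been proved for a hyperbolic sigma model \cite{DSZ}, and for strongly coupled gauge theories and the related dimer models \cite{SS,Tag}. None of these results determines the joint law of eigenvalues. To our knowledge, random matrix statistics have not been proved before for a lattice model with short-range disorder of fixed range in the infinite volume limit.

We prove them for a chiral band matrix whose law contains the fermion determinant, as the law of the gauge field does in unquenched QCD. The idea is the following. A matrix entry between two sites at a large fixed distance has a very small variance, but this variance does not depend on the volume. Integrating by parts in these entries alone therefore gives exact identities for the microscopic spectrum. If the eigenvectors are evenly spread at that distance, the identities are the loop equations of the chiral unitary ensemble. We obtain the necessary control of the eigenvectors from an infrared bound, and we show that the loop equations determine the spectrum up to its scale.

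Several tools are taken from earlier work. The duality for products of characteristic polynomials goes back to Ref.~\cite{BreHik} and was used for band matrices in Ref.~\cite{Shc}. The infrared bound is that of Fr\"ohlich, Simon and Spencer \cite{FSS}. Equidistribution of eigenvectors was used to prove universality for wide bands in Ref.~\cite{BEYY}. Bourgade and Huang recently characterized local random matrix statistics by loop equations \cite{BH}, and the conditional laws of the Bessel process were studied in Refs.~\cite{Buf,MS}. We give a separate uniqueness proof for the hard edge.

The model and the result are stated in Sec.~\ref{sec2}. In Sec.~\ref{sec3} we review the dual spin system and draw some first bounds from it. The loop equations are derived in Sec.~\ref{sec4} and solved in Sec.~\ref{sec5}. In Sec.~\ref{sec6} we compute the partition function and bound the condensate. Section~\ref{sec7} discusses what remains open.

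\section{Preliminaries}\label{sec2}

Let $d\geq3$, let $L$ be even, and let $V=L^d$ be the number of sites of the torus $(\mathbb{Z}/L\mathbb{Z})^d$. The lattice Laplacian $-\Delta$ has the symbol $\eps(p)=2\sum_i(1-\cos p_i)$. We write
\begin{equation}
 g_d=\int_{[-\pi,\pi]^d}\frac{dp}{(2\pi)^d\,\eps(p)},\qquad g_3\approx0.253,\quad g_4\approx0.155 .
\end{equation}
For a fixed band width $w>0$ we use the variance profile of Ref.~\cite{DPS},
\begin{equation}
 S=(1-w^2\Delta)^{-1}.
\end{equation}
Its rows sum to one and its entries decay exponentially. At any given distance the entries are bounded below by a positive constant independent of $L$.

Let $\gamma$ be the law of the $V\times V$ matrix $W$ with independent, centered, circular complex Gaussian entries of variance $S_{uv}$. The Dirac operator is
\begin{equation}
 D=\begin{bmatrix}0&W\\-W^\dagger&0\end{bmatrix}.
\end{equation}
Its eigenvalues are $\pm i\lambda_j$, where $\lambda_1\leq\lambda_2\leq\ldots$ are the singular values of $W$. For $n$ flavors with masses $x_a/V$, $x_a\geq0$, the partition function and the ensemble are
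\begin{equation}\label{ens}
 Z(\bx)=\int\prod_{a=1}^n\det\Big(D+\frac{x_a}{V}\Big)d\gamma,\qquad
 d\PP_\bx=\frac1{Z(\bx)}\prod_{a=1}^n\det\Big(D+\frac{x_a}{V}\Big)d\gamma .
\end{equation}
If all $x_a$ equal $x$ we write $Z(x)$, $\PP_x$ and $\E_x$. We set $y_j=(V\lambda_j)^2$, with $y_j=\infty$ for $j>V$, and
\begin{equation}
 f(x)=\prod_j\Big(1+\frac{x^2}{y_j}\Big),\qquad s(x)=\sum_j\frac{x}{x^2+y_j}.
\end{equation}
Thus $f(x)=\det(D+x/V)/\det D$, and $s(x)=(2V)^{-1}\tr(D+x/V)^{-1}$ is the condensate of a single configuration. Notice that $xs(x)$ increases and $s(x)/x$ decreases with $x$.

The \emph{Bessel process of index $n$} is the determinantal point process $0<\zeta_1<\zeta_2<\ldots$ with kernel
\begin{equation}
 \sqrt{\zeta\zeta'}\,\frac{\zeta J_{n+1}(\zeta)J_n(\zeta')-\zeta'J_n(\zeta)J_{n+1}(\zeta')}{\zeta^2-\zeta'^2}.
\end{equation}
Replacing $S_{uv}$ by $1/V$ gives the chiral Gaussian unitary ensemble, which we call the \emph{mean-field model}. In that model $(2V\lambda_j)_j$ converges under $\PP_0$ to $(\zeta_j)_j$ \cite{VZ,For}. The mean density of the Bessel process tends to $1/\pi$, and the variance of the number of points in an interval is at most its mean. Hence $\zeta_j/j\to\pi$ almost surely.

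\begin{theorem}\label{main}
Fix $d\geq3$, $n\geq2$ and $w>0$. Every sequence of even $L\to\infty$ has a subsequence for which the following holds. There is a random variable $\Sigma\in[0,1]$, independent of the Bessel process $\zeta$ of index $n$, such that:
\begin{enumerate}
\item[(i)] Under $\PP_0$, the sequence $(2V\lambda_j)_{j\geq1}$ converges in law to $(\zeta_j/\Sigma)_{j\geq1}$ in $(0,\infty]^{\mathbb N}$.
\item[(ii)] Almost surely, $\Sigma^2\geq1-ng_d/w^2$.
\item[(iii)] For every $\bx$, the limit under $\PP_\bx$ is the law in (i) reweighted by $\prod_af(x_a)$. Moreover, with $dU$ the normalized Haar measure and $\bx$ read as a diagonal matrix,
\begin{equation}\label{LSlaw}
 \frac{Z(\bx)}{Z(0)}\longrightarrow\E\int_{{\rm U}(n)}\exp\big(2\Sigma\RE\tr\bx U\big)\,dU .
\end{equation}
\end{enumerate}
\end{theorem}

The subsequence and the variable $\Sigma$ disappear when the spectrum is unfolded.

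\begin{corollary}\label{cor}
Let $w^2>ng_d$. Under $\PP_0$, as $L\to\infty$ through all even integers,
\begin{equation}
 (\lambda_j/\lambda_1)_{j\geq1}\longrightarrow(\zeta_j/\zeta_1)_{j\geq1}\quad\text{in law}.
\end{equation}
Furthermore, $(2s(X)V\lambda_j)_{j\geq1}$ converges in law to $\zeta$ if first $L\to\infty$ and then $X\to\infty$.
\end{corollary}

In four dimensions, for example, the corollary applies to $w=1$ with two to six flavors. Below, $C$ denotes constants that do not depend on $L$, and $\|\cdot\|$ without a subscript is the Hilbert--Schmidt norm.

\section{Review of the dual representation}\label{sec3}

Let $\Phi_u$ be $n\times n$ matrices whose entries $\Phi^{ab}$ are independent circular complex Gaussian fields with covariance $S$. For diagonal $V\times V$ matrices $\mu^a,\nu^a$ put $\mu_u=\diag(\mu^1_u,\ldots,\mu^n_u)$, and define $\nu_u$ likewise. The duality is
\begin{equation}\label{dual}
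 \int\prod_{a=1}^n\det\begin{bmatrix}\mu^a&W\\-W^\dagger&\nu^a\end{bmatrix}d\gamma
 =\E_\Phi\prod_u\det(\mu_u+\Phi_u)\det(\nu_u+\Phi_u^\dagger).
\end{equation}
To see this, write the left-hand determinants as a Grassmann integral of the exponential of
$\sum_a(\bar\chi^a\mu^a\chi^a+\bar\eta^a\nu^a\eta^a+\bar\chi^aW\eta^a-\bar\eta^aW^\dagger\chi^a)$.
The average over $W$ replaces the last two terms by $\sum_{uv,ab}S_{uv}\,\bar\chi^a_u\chi^b_u\,\bar\eta^b_v\eta^a_v$. The same quartic term results from averaging the exponential of $\sum_u(\bar\chi_u\Phi_u\chi_u+\bar\eta_u\Phi_u^\dagger\eta_u)$. The Grassmann integral then factorizes over the sites and gives Eq.~\eqref{dual}.

For equal masses $m=x/V$ the right-hand side has a nonnegative weight. It defines an expectation $\langle\cdot\rangle_x$ with density proportional to
\begin{equation}\label{spin}
 \exp\Big[-w^2\sum_{\langle uv\rangle}\|\Phi_u-\Phi_v\|^2\Big]\prod_ue^{-\|\Phi_u\|^2}|\det(m+\Phi_u)|^2 .
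\end{equation}
Put $\xi^a=S^{-1}\Phi^{aa}$. Gaussian integration by parts in $\Phi$ turns Eq.~\eqref{dual} into
\begin{equation}\label{gen}
 \frac1{Z(x)}\int\prod_{a=1}^n\det\begin{bmatrix}m+j^a&W\\-W^\dagger&m+k^a\end{bmatrix}d\gamma
 =\Big\langle\exp\sum_a\big(j^a\!\cdot\bar\xi^a+k^a\!\cdot\xi^a-j^a\!\cdot S^{-1}k^a\big)\Big\rangle_x ,
\end{equation}
where $j^a,k^a$ are functions on the torus. With the zero mode $M=V^{-1}\sum_u\Phi_u$, constant sources give
\begin{equation}\label{Zdual}
 \frac{Z(\bx)}{Z(0)}=\big\langle\exp\big(2\RE\tr\bx M-V^{-1}\tr\bx^2\big)\big\rangle_0 .
\end{equation}

The measure \eqref{spin} is a nearest-neighbor ferromagnet. Gaussian domination \cite{FSS} holds for such a measure whatever the single-site weight. It states that for matrix-valued $j$ with $\sum_uj_u=0$,
\begin{equation}
 \Big\langle\exp\Big(2\RE\sum_u\tr j_u^\dagger\Phi_u\Big)\Big\rangle_x\leq\exp\sum_{p\neq0}\frac{\|\hat\jmath(p)\|^2}{w^2\eps(p)} .
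\end{equation}
Fields are Fourier transformed unitarily. Averaging over Gaussian $j$ gives, for $0\leq t_p<w^2\eps(p)$,
\begin{equation}\label{GD}
 \Big\langle\exp\sum_{p\neq0}t_p\|\hat\Phi(p)\|^2\Big\rangle_x\leq\prod_{p\neq0}\Big(1-\frac{t_p}{w^2\eps(p)}\Big)^{-n^2}.
\end{equation}
In particular
\begin{equation}\label{IR4}
 \big\langle\|\hat\Phi(p)\|^4\big\rangle_x^{1/2}\leq C/\eps(p),\qquad p\neq0 .
\end{equation}

\begin{lemma}\label{apriori}
\begin{enumerate}
\item[(a)] Under $\langle\cdot\rangle_0$, the variable $V\|M\|^2$ is stochastically dominated by a Gamma variable of shape $n^2+nV$.
\item[(b)] For $0\leq x\leq X\leq V$ we have $1\leq Z(X)/Z(x)\leq e^{CX}$ and $d\PP_x/d\PP_X\leq e^{CX}$.
\item[(c)] For fixed $x>0$ and $k\geq1$, the moments $\E_x\,s(X)^k$ are bounded uniformly in $L$ and in $X\geq x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given the nonzero modes, $M$ has density proportional to $e^{-V\|M\|^2}|F(M)|^2$, with $F$ a holomorphic polynomial of degree at most $nV$. The homogeneous parts of $F$ are orthogonal under $M\mapsto e^{i\theta}M$. So $V\|M\|^2$ is a mixture of Gamma variables of shapes $n^2+k$ with $k\leq nV$.

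(b) Insert $2\RE\tr M\leq2n+\|M\|^2/2$ in Eq.~\eqref{Zdual}. By (a),
\[
 Z(X)/Z(0)\leq e^{2nX}(1-X/2V)^{-n^2-nV}\leq e^{CX}.
\]
Both claims follow because $\det(D+m)$ increases with $m\geq0$.

(c) We have $\log[f(X)/f(x)]\geq(1-x^2/X^2)Xs(X)$. For $\max(1,2x)\leq X\leq V$, part (b) gives $\E_x\exp[\frac34nXs(X)]\leq e^{CX}$. Jensen's inequality then bounds $\E_x\exp[\frac34ns(X)]$. For $X>V$ we have $s(X)\leq1$. The remaining values of $X$ are covered by the monotonicity of $Xs(X)$.
\end{proof}

The lemma also holds in the mean-field model. There all $\Phi_u$ equal $M$, and Eq.~\eqref{Zdual} holds with the density $e^{-V\|M\|^2}|\det M|^{2V}$.

\section{Derivation of the loop equations}\label{sec4}

Throughout this section $x>0$ is fixed. For $X>0$ and $m=X/V$ we write
\begin{equation}
 (D+m)^{-1}=\begin{bmatrix}G^+(X)&-Y(X)\\Y(X)^\dagger&G^-(X)\end{bmatrix}.
\end{equation}
Here $G^+=m(m^2+WW^\dagger)^{-1}$, $G^-=m(m^2+W^\dagger W)^{-1}$ and $Y=W(m^2+W^\dagger W)^{-1}$. Both $G^\pm$ are positive and have trace $Vs(X)$. With $A(X)=\log\det(D+m)$ and $\partial_{uv}=\partial/\partial W_{uv}$,
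\begin{equation}\label{der}
 \bar\partial_{uv}A=Y_{uv},\qquad\partial_{uv}Y_{u'v'}=G^+_{u'u}G^-_{vv'} .
\end{equation}

\subsection{Averages over a large finite distance}\label{sec41}

Let $K=K_r$ be the convolution of the uniform distribution on a cube of side $r$ with its reflection. This is a symmetric stochastic matrix of finite range whose symbol satisfies $0\leq\hat K(p)\leq1$. The matrix $K^\circ_{uv}=K_{uv}-1/V$ has the same symbol for $p\neq0$ and annihilates the constants. Put
\begin{equation}
 \delta=\frac1V\sum_{p\neq0}\frac{\hat K(p)}{\eps(p)} .
\end{equation}
Since $1/\eps$ is integrable for $d\geq3$, we have $\lim_{r\to\infty}\limsup_{L\to\infty}\delta=0$. We call a random variable \emph{negligible} if its $L^1(\PP_x)$ norm vanishes in the same double limit.

\begin{lemma}\label{flat}
For each $X\geq x$ the following variables, evaluated at $X$, are negligible:
\[
 \Gamma^\pm=\frac1V\sum_{uv}K^\circ_{uv}G^\pm_{uu}G^\pm_{vv},\qquad
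 \Omega^\pm=\frac1V\sum_{uv}K^\circ_{uv}|G^\pm_{uv}|^2,
\]
\[
 e_1=\frac1V\sum_{uv}K^\circ_{uv}G^+_{uu}G^-_{vv},\qquad
 e_2=\frac1V\sum_{uv}K^\circ_{uv}|Y_{uv}|^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{apriori}(b) it suffices to bound their $L^1(\PP_X)$ norms by $C\delta$. The variables $\Gamma^\pm$ are nonnegative because $K^\circ$ is positive semidefinite. So are the $\Omega^\pm$, by the Schur product theorem.

Let $N_a=V^{-1}\bar\xi^a\cdot K^\circ\xi^a$ and $b=V^{-1}\tr K^\circ S^{-1}$. The symbol of $S^{-1}$ is bounded. Hence Eq.~\eqref{IR4} and Minkowski's inequality give $\langle N_a^2\rangle_X^{1/2}\leq C\delta$, and also $0\leq b\leq C\delta$.

We now differentiate Eq.~\eqref{gen} at vanishing sources. Two derivatives in $j$, in different flavors or in the same flavor, give
\[
 \E_X\Gamma^+=V^{-1}\langle\bar\xi^1\cdot K^\circ\bar\xi^2\rangle_X,\qquad
 \E_X(\Gamma^+-\Omega^+)=V^{-1}\langle\bar\xi^1\cdot K^\circ\bar\xi^1\rangle_X .
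\]
Both are $O(\delta)$ by the Cauchy--Schwarz inequality. Derivatives in $k$ give the same bounds for $\Gamma^-$ and $\Omega^-$. Next, $|e_1|\leq(\Gamma^+\Gamma^-)^{1/2}$.

Finally, applying $\partial_{j^a_u}\partial_{k^a_v}$ to one determinant multiplies it by $G^+_{uu}G^-_{vv}+|Y_{uv}|^2$. We contract this with $K^\circ/V$ in each of the flavors $1$ and $2$ and obtain
\begin{equation}\label{variance}
 \E_X(e_1+e_2)^2=\big\langle(N_1-b)(N_2-b)\big\rangle_X\leq C\delta^2 .
\end{equation}
This bounds $e_2$.
\end{proof}

This lemma is the reason for the condition $n\geq2$. The second flavor turns the usual infrared bound on an average into the variance bound \eqref{variance}.

Let $W=\sum_j\lambda_j\psi_j\phi_j^\dagger$ be the singular value decomposition and put $\ell_j=V\lambda_j$. For a real function $a$ define $Y_a=V\sum_ja(\ell_j)\psi_j\phi_j^\dagger$. Then $Y(X)=Y_{a_X}$ with $a_X(\ell)=\ell/(\ell^2+X^2)$. We compare the two positive semidefinite forms
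\begin{equation}
 (Y,Y')_K=\frac1V\sum_{uv}K_{uv}Y_{uv}\overline{Y'_{uv}},\qquad
 (Y,Y')_*=\frac1{V^2}\tr YY'^\dagger .
\end{equation}
The second one is spectral, $(Y_a,Y_b)_*=\sum_ja(\ell_j)b(\ell_j)$.

\begin{lemma}\label{forms}
Let each of $a$ and $b$ be either one of the functions $a_X$ with $X\geq x$, or a continuous function that is $O(1/(1+\ell^2))$. Then $(Y_a,Y_b)_K-(Y_a,Y_b)_*$ is negligible.
\end{lemma}

\begin{proof}
Define the overlaps
\[
 o^+_{jk}(p)=\sum_ue^{ip\cdot u}\psi_j(u)\overline{\psi_k(u)},\qquad
 o^-_{jk}(p)=\sum_ue^{ip\cdot u}\phi_j(u)\overline{\phi_k(u)},
\]
and put $\omega_j=x/(x^2+\ell_j^2)$. The Fourier expansion of $K^\circ$ gives
\begin{align}
 (Y_a,Y_b)_K-(Y_a,Y_b)_*&=\sum_{p\neq0}\hat K(p)\sum_{jk}a(\ell_j)b(\ell_k)\,o^+_{jk}(p)\overline{o^-_{jk}(p)},\\
 \Omega^\pm(x)&=\sum_{p\neq0}\hat K(p)\sum_{jk}\omega_j\omega_k\,|o^\pm_{jk}(p)|^2 .\label{Omega}
\end{align}
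If both $a$ and $b$ are $O(1/(1+\ell^2))$, the first line is at most $C(\Omega^+\Omega^-)^{1/2}$ in modulus. It is therefore negligible.

In general, take $X'\geq x$ and write $a=a'+c\,a_{X'}$ with $c\in\{0,1\}$ and $a'=O(1/(1+\ell^2))$. Decompose $b$ in the same way. By Lemma~\ref{apriori}(c),
\[
 \E_x\|Y(X')\|_*^2\leq\E_x\,s(X')/X'\leq C/X',\qquad\E_x\|Y_{a'}\|_*^2+\E_x\|Y_{b'}\|_*^2\leq C ,
\]
with $C$ independent of $X'$. In the double limit the same bounds hold for $\|\cdot\|_K$. For $Y_{a'}$ and $Y_{b'}$ this is the case already proved. For $Y(X')$ it holds because $e_2(X')$ is negligible.

By the Cauchy--Schwarz inequality, the terms containing $Y(X')$ thus contribute $O(X'^{-1/2})$ in $L^1$ to either form. The difference of the remaining terms is negligible. Let $X'\to\infty$.
\end{proof}

\subsection{The Gaussian term}\label{sec42}

Integration by parts in the entries selected by $K$ produces the matrix
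\begin{equation}
 B_{uv}=\kappa_{uv}W_{uv},\qquad\kappa_{uv}=K_{uv}/S_{uv}.
\end{equation}
The weights $\kappa_{uv}$ are large, but $\sum_{uv}\kappa_{uv}^2\leq C_rV$ with $C_r$ independent of $L$. The next lemma shows that $B$ does not couple to the small eigenvalues. Its proof is an identity of Bochner--H\"ormander type \cite{Hor}, and its role is similar to that of the Vafa--Witten bound \cite{VW}.

\begin{lemma}\label{gauss}
For fixed $r$ and $X,X'\geq x$, the variable $V^{-1}\tr B^\dagger\big(Y(X)-Y(X')\big)$ tends to zero in $L^2(\PP_x)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Consider the holomorphic vector field $\mathcal D=\sum_{uv}B_{uv}\partial_{uv}$. The Lebesgue density of $\PP_X$ is proportional to $\exp[nA(X)-\sum|W_{uv}|^2/S_{uv}]$. Hence $\E_X[\mathcal DF+\Theta F]=0$ for smooth $F$ of polynomial growth, where
\[
 \Theta=n\,\mathcal DA(X)-\sum_{uv}\kappa_{uv}\Big(\frac{|W_{uv}|^2}{S_{uv}}-1\Big).
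\]
We take $F=\bar\Theta$. By Eq.~\eqref{der}, $\overline{\mathcal DA}=\tr B^\dagger Y$ and $\mathcal D\tr B^\dagger Y=\tr B^\dagger G^+BG^-\geq0$. Therefore
\begin{equation}
 \E_X|\Theta|^2+n\,\E_X\tr B^\dagger G^+BG^-=\sum_{uv}\kappa_{uv}^2\,\frac{\E_X|W_{uv}|^2}{S_{uv}} .
\end{equation}
Given the other entries, $W_{uv}$ has a Gaussian density multiplied by a nonnegative polynomial of degree at most $2n$. Norms on polynomials of bounded degree are equivalent, so $\E_X|W_{uv}|^2\leq CS_{uv}$. Thus $\E_X|\Theta/V|^2\leq C_r/V$.

By Lemma~\ref{apriori}(b), $\bar\Theta/V$ also tends to zero in $L^2(\PP_x)$. The second term of $\Theta$ does not depend on $X$, and it cancels when we subtract the same statement for $X'$.
\end{proof}

\subsection{The infinite volume limit}\label{sec43}

A \emph{statistic} is a sum $H=\sum_jh(y_j)$, where $h$ is real and smooth on $[0,\infty)$ with $h=O(1/(1+y))$ and $h'=O(1/(1+y)^2)$. Points at infinity contribute zero. A function $F$ is \emph{admissible} if it is a smooth function of finitely many statistics and is bounded together with its first derivatives in these statistics.

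The space $[0,\infty]^{\mathbb N}$ is compact, so we may pass to a subsequence along which the law of $y=(y_j)_j$ under $\PP_x$ converges. We denote the limit by $\PP_x^\infty$. For $X\geq1$ we have
\begin{equation}\label{tails}
 \#\{j:y_j\leq X^2\}\leq2Xs(X),\qquad\sum_{y_j>X^2}\frac1{1+y_j}\leq\frac{2s(X)}X .
\end{equation}
Together with Lemma~\ref{apriori}(c), this shows that the limiting configuration is locally finite. It also shows that statistics converge jointly with $y$, with all their moments. Lemma~\ref{apriori}(c) therefore holds for $\PP^\infty_x$ as well.

Write $v[y,y']=(v(y)-v(y'))/(y-y')$, with $v[y,y]=v'(y)$.

\begin{proposition}\label{loop}
Let $v$ be a $C^1$ function of $t=1/(y+x^2)\in[0,x^{-2}]$ that vanishes at $y=0$ and at $y=\infty$. For every admissible $F$,
\begin{equation}\label{LE}
 \E^\infty_x\bigg[\sum_jv(y_j)\frac{\partial F}{\partial y_j}+F\Big(\sum_{j,k}v[y_j,y_k]+n\sum_j\frac{v(y_j)}{y_j+x^2}\Big)\bigg]=0 .
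\end{equation}
\end{proposition}

\begin{proof}
At finite $L$ we integrate by parts with the vector field $V^{-1}\sum_{uv}K_{uv}Y_{uv}(X)\partial_{uv}$, where $X\geq x$. For a statistic $H$ we have $\partial_{uv}H=\overline{(Y_a)_{uv}}$ with $a(\ell)=\ell h'(\ell^2)$. Let $F=F(H_1,\ldots,H_q)$ have partial derivatives $F_i$, and let $a_i$ correspond to $H_i$. Using Eq.~\eqref{der} we obtain the exact identity
\begin{multline}
 \E_x\bigg[\sum_iF_i\,(Y(X),Y_{a_i})_K\\
 +F\Big(s(X)^2+e_1(X)+n\,(Y(X),Y(x))_K-\frac1V\tr B^\dagger Y(X)\Big)\bigg]=0 .
\end{multline}
We subtract the same identity at $X'\geq x$ and let $L\to\infty$, then $r\to\infty$. The terms with $B$ disappear by Lemma~\ref{gauss}, and those with $e_1$ by Lemma~\ref{flat}. By Lemma~\ref{forms}, the forms $(\cdot,\cdot)_K$ may be replaced by $(\cdot,\cdot)_*$.

Put $v_X(y)=y/(y+X^2)$. Then
\begin{gather*}
 (Y(X),Y_{a_i})_*=\sum_jv_X(y_j)h_i'(y_j),\qquad
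 (Y(X),Y(x))_*=\sum_j\frac{v_X(y_j)}{y_j+x^2},\\
 s(X)^2=\sum_{j,k}v_X[y_j,y_k].
\end{gather*}
This proves Eq.~\eqref{LE} for $v=v_X-v_{X'}$.

Write $v(y)=\tilde v(t)$. Then $v[y,y']=-tt'\,\tilde v[t,t']$ and $|v|\leq t\sup|\tilde v'|$. So the integrand in Eq.~\eqref{LE} is bounded by $C\|\tilde v\|_{C^1}(1+s(x))^2$, and the equation is preserved by limits in $C^1$. Differentiating $v_X$ repeatedly in $X^2$ at $X=x$ gives multiples of $t^k(1-x^2t)$, $k\geq1$. These polynomials span a dense subspace of the $C^1$ functions that vanish at both ends of $[0,x^{-2}]$.
\end{proof}

The proposition also holds in the mean-field model. There we take $K_{uv}=1/V$, so that $K^\circ=0$ and $B=W$, and we use $V^{-1}\tr W^\dagger Y(X)=1-Xs(X)/V$.

\section{Solution of the loop equations}\label{sec5}

In this section we use only Proposition~\ref{loop} and Lemma~\ref{apriori}. The results therefore apply to the band matrix and to the mean-field model alike.

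\subsection{The asymptotic density}

\begin{lemma}\label{density}
Under $\PP_x^\infty$ the limit $\Sigma=\lim_{X\to\infty}s(X)$ exists almost surely, and $j/\sqrt{y_j}\to2\Sigma/\pi$.
\end{lemma}

\begin{proof}
Let $X'\geq X\geq\max(1,x)$ and
\[
 \mathcal E(X)=s(X)^2+n\sum_j\frac{y_j}{(y_j+X^2)(y_j+x^2)} .
\]
We apply Eq.~\eqref{LE} with $v=v_X-v_{X'}$ and $F=\mathcal E(X)-\mathcal E(X')$. This $F$ is allowed after a truncation, because statistics have all moments. The result is
\[
 \E^\infty_xF^2=-\E_x^\infty\sum_jv(y_j)\frac{\partial F}{\partial y_j}.
\]
We have $0\leq v\leq v_X\leq1$, so for $X''\in\{X,X'\}$,
\[
 \sum_jv(y_j)\Big|\frac{\partial\mathcal E(X'')}{\partial y_j}\Big|\leq\frac{2s(X'')^2}{X^2}+\frac{n\,s(X)}{X^3}.
\]
Thus $\E_x^\infty F^2\leq C/X^2$. Moreover $0\leq\mathcal E(X)-s(X)^2\leq ns(X)/X$. It follows that $s(X)^2$ converges in $L^2$, with error $O(1/X)$.

The Borel--Cantelli lemma gives almost sure convergence along the integers. The monotonicity of $Xs(X)$ and of $s(X)/X$ extends it to real $X$. For $\Sigma>0$ the last claim is the Tauberian theorem for the Stieltjes transform \cite[Theorem~1.7.4]{BGT}. For $\Sigma=0$ it follows from Eq.~\eqref{tails}.
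\end{proof}

The variable $\Sigma$ does not depend on any finite number of the $y_j$. Lemma~\ref{density} is the Banks--Casher relation \cite{BC} for a single configuration.

\subsection{The conditional distributions}

\begin{lemma}\label{dlr}
Under $\PP^\infty_x$ the configuration is almost surely either empty or infinite. In the second case, given $(y_l)_{l>k}$, the first $k$ points have a density proportional to
\begin{equation}\label{cond}
 \prod_{i<j\leq k}(y_j-y_i)^2\prod_{i\leq k}\Big[(y_i+x^2)^n\prod_{l>k}\Big(1-\frac{y_i}{y_l}\Big)^2\Big]
\end{equation}
on $0<y_1<\ldots<y_k<y_{k+1}$.
\end{lemma}

\begin{proof}
Choose $b>0$ that is almost surely not a point of the configuration. Only countably many values are excluded. Let $v$ be smooth, with compact support in $[0,b)$ and $v(0)=0$.

The vector field $\sum_jv(y_j)\partial/\partial y_j$ annihilates every statistic whose function $h$ is constant on $[0,b]$. Such statistics determine the number $k$ of points below $b$ and the positions of all other points. Hence Eq.~\eqref{LE} holds conditionally on these data. For the conditional law $\mu$ on $\{0\leq y_1\leq\ldots\leq y_k<b\}$ it reads
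\begin{equation}\label{LEc}
 \int\bigg[\sum_{j\leq k}v(y_j)\frac{\partial F}{\partial y_j}+F\Big(\sum_{i,j\leq k}v[y_i,y_j]+\sum_{j\leq k}v(y_j)\mathcal U'(y_j)\Big)\bigg]d\mu=0 .
\end{equation}
Here $\mathcal U(y)=n\log(y+x^2)+2\sum_{l>k}\log(1-y/y_l)$ is smooth on $[0,b)$. By separability, almost surely this holds for all such $v$ and all smooth functions $F$ of finitely many statistics of the first $k$ points.

We first exclude multiple points. Suppose that exactly $q\geq2$ coordinates of a configuration $y^*$ equal $c>0$. Let $\chi$ be a bump function that equals one near $c$ and vanishes near zero and near the other coordinates of $y^*$. Put
\[
 \bar y=\frac1q\sum_j\chi(y_j)y_j,\qquad\sigma=\sum_j\chi(y_j)(y_j-\bar y)^2 .
\]
Power sums separate configurations. So there is an admissible $F_0\geq0$, positive at $y^*$ and supported in a neighborhood of $y^*$ on which all $\chi(y_j)$ are constant. Let $\theta$ be a smooth cutoff with compact support that equals one near zero, and set $F=F_0\,\theta(\sigma/\eta)$.

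Apply Eq.~\eqref{LEc} to the pairs $(y\chi,F)$ and $(\chi,\bar yF)$, and subtract. The resulting vector field is the dilation of the $q$ points about $\bar y$. We let $\eta\to0$ and collect the terms.
\begin{itemize}
\item The double sum over the $q$ points contributes $q^2F$.
\item The derivative of the factor $\bar y$ contributes $-F$.
\item The derivative of the cutoff is $2F_0\,(\sigma/\eta)\,\theta'(\sigma/\eta)$. It is bounded and tends to zero pointwise.
\item All other terms contain a factor $y_j-\bar y=O(\sqrt\eta)$.
\end{itemize}
Therefore $(q^2-1)\int_{\sigma=0}F_0\,d\mu=0$.

If instead $q\geq1$ coordinates equal $c=0$, we take $\chi=1$ near zero, set $\bar y=0$ and use only the first pair. This gives $q^2\int_{\sigma=0}F_0\,d\mu=0$. Each pattern of coincidences is covered by countably many of these neighborhoods. So $\mu$ is carried by the open set $0<y_1<\ldots<y_k<b$.

On this connected set the power sums are coordinates, and $v$ can be localized near a single $y_j$. Equation~\eqref{LEc} then says that $\mu$, divided by the function \eqref{cond}, has vanishing distributional gradient. Hence $\mu$ has the density \eqref{cond}, restricted to $y_k<b$.

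For infinite configurations the lemma follows by letting $b$ increase to $y_{k+1}$. Suppose that there were exactly $k\geq1$ points with positive probability. On that event their law would be a constant multiple of \eqref{cond} for every $b$. This is impossible, since that function has infinite integral.
\end{proof}

In particular $y_1>0$, so that $f(x)<\infty$ almost surely. We can now change the masses. For $x_a\leq x$ the function $\prod_af(x_a)/f(x)^n$ is bounded by one. By Eq.~\eqref{tails} it converges jointly with $y$, and by Lemma~\ref{apriori}(b) its expectation is at least $e^{-Cx}$.

Taking all $x_a=0$, we see that the law under $\PP_0$ converges to a measure $\PP_0^\infty\propto f(x)^{-n}\PP_x^\infty$, which is equivalent to $\PP^\infty_x$. We pass to a subsequence that works for all integers $x\geq1$. Then, for every $\bx$,
\begin{equation}\label{reweight}
 \PP_\bx\longrightarrow\frac{\prod_af(x_a)}{\E_0^\infty\prod_af(x_a)}\,\PP_0^\infty,\qquad
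 \frac{Z(\bx)}{Z(0)}\longrightarrow\E_0^\infty\prod_af(x_a).
\end{equation}
Lemmas~\ref{density} and~\ref{dlr} hold for $\PP_0^\infty$, with $x=0$ in Eq.~\eqref{cond}.

\subsection{Comparison with the chiral unitary ensemble}

Let $\pi_k(\,\cdot\mid y)$ be the probability measure \eqref{cond} at $x=0$. It depends only on $(y_l)_{l>k}$, and it has two further properties.

First, it is covariant under a common rescaling of all points. This is special to the hard edge with massless flavors.

Second, it is stochastically increasing in $(y_l)_{l>k}$. Indeed, the logarithm of each factor $(y_j-y_i)_+^2$ with $i<j$ is a concave function of $y_j-y_i$. Up to factors that depend on one point, the density is therefore log-supermodular in the inner and outer points jointly. The inequality of Holley and Preston \cite[Theorem~2.2]{KR} applies. It states that two probability densities on $\mathbb R^k$ with $\rho(y\wedge y')\rho'(y\vee y')\geq\rho(y)\rho'(y')$ satisfy $\int\Psi\rho\leq\int\Psi\rho'$ for all bounded increasing $\Psi$.

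\begin{proof}[Proof of Theorem~\ref{main}(i)]
Let $y$ have the law $\PP_0^\infty$. Let $y'_j=\zeta_j^2/4$, where $\zeta$ is an independent Bessel process of index $n$. Then $y'$ is the limit of the mean-field model. So its conditional laws are also given by $\pi_k$, and $j/\sqrt{y'_j}\to2/\pi$.

Since $\Sigma$ is a function of $(y_l)_{l>k}$ for every $k$, conditioning on $\Sigma$ does not change the conditional laws $\pi_k$. Suppose $\Sigma>0$ and put $\tilde y=\Sigma^2y$. By scale covariance, $\tilde y$ has the conditional laws $\pi_k$. By Lemma~\ref{density}, $\tilde y_j/y_j'\to1$.

Let $\Psi$ be a bounded, continuous, increasing function of finitely many coordinates, and let $\eta>0$. The probability that $\tilde y_l\leq(1+\eta)y'_l$ for all $l>k$ tends to one as $k\to\infty$. Monotonicity and scale covariance give
\begin{align*}
 \E[\Psi(\tilde y)\mid\Sigma]&=\E\big[\pi_k(\Psi\mid\tilde y)\,\big|\,\Sigma\big]\\
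 &\leq\E\,\pi_k\big(\Psi\mid(1+\eta)y'\big)+o(1)=\E\,\Psi\big((1+\eta)y'\big)+o(1).
\end{align*}
The reverse inequality holds with $1-\eta$. We let $k\to\infty$ and then $\eta\to0$. Thus, given $\Sigma>0$, the sequence $\Sigma^2y$ has the law of $y'$.

If $\Sigma=0$ and the configuration is infinite, then $y_j/y'_j\to\infty$. The same comparison shows that $y$ stochastically dominates every multiple of $y'$, which is impossible. So the configuration is empty when $\Sigma=0$. In both cases $2\sqrt{y_j}$ has the law stated in (i). The bound $\Sigma\leq1$ is proved in the next section.
\end{proof}

\section{The partition function and the condensate}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
The statement about $\PP_\bx$ is Eq.~\eqref{reweight}. It remains to compute $\E_0^\infty\prod_af(x_a)$.

In the mean-field model, $M$ has the density $e^{-V\|M\|^2}|\det M|^{2V}$. By Laplace's method it converges in law to a Haar unitary matrix. Its exponential moments are bounded by Lemma~\ref{apriori}(a). So Eqs.~\eqref{Zdual} and \eqref{reweight} give the familiar identity \cite{SV}
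\[
 \E\prod_a\prod_j\Big(1+\frac{4x_a^2}{\zeta_j^2}\Big)=\int_{{\rm U}(n)}\exp(2\RE\tr\bx U)\,dU .
\]
For the band matrix we condition on $\Sigma$ and use part (i). This replaces $\bx$ by $\Sigma\bx$ and proves Eq.~\eqref{LSlaw}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and of $\Sigma\leq1$]
Under $\langle\cdot\rangle_0$ the matrix $M$ has bounded exponential moments, and its law is invariant under left and right multiplication by unitary matrices. The Laplace transform of such a law is determined by its values at nonnegative diagonal matrices. Comparing Eqs.~\eqref{Zdual} and \eqref{LSlaw}, we conclude that $M$ converges in law to $\Sigma U$, with $U$ an independent Haar unitary matrix. In particular
\begin{equation}\label{Mlimit}
 \|M\|^2\longrightarrow n\Sigma^2\quad\text{in law}.
\end{equation}
Lemma~\ref{apriori}(a) now gives $\Sigma\leq1$.

For the lower bound write $\|M\|^2=(Q-Q')/V$, where
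\[
 Q=\sum_p\big(1+w^2\eps(p)\big)\|\hat\Phi(p)\|^2
\]
and $Q'$ is the same sum without $p=0$. At zero mass, the density \eqref{spin} is $e^{-Q}$ times a homogeneous polynomial of degree $2nV$ on $\mathbb C^{n^2V}$. Hence $Q$ is a Gamma variable of shape $(n^2+n)V$, and $Q/V\to n^2+n$ in probability.

Put $b_p=1+1/(w^2\eps(p))$, which is at most $CL^2$, and take $t=L^{-5/2}$. By Eq.~\eqref{GD},
\[
 \log\langle e^{tQ'}\rangle_0\leq-n^2\sum_{p\neq0}\log(1-tb_p)=tV\,n^2\Big(1+\frac{g_d}{w^2}+o(1)\Big).
\]
Since $d\geq3$, we have $tV\to\infty$. Markov's inequality shows that, for every $\eta>0$, the bound $Q'/V\leq n^2(1+g_d/w^2)+\eta$ holds with probability tending to one. Together with Eq.~\eqref{Mlimit}, this gives $n\Sigma^2\geq n-n^2g_d/w^2$ almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $w^2>ng_d$, then $\Sigma$ is bounded away from zero, uniformly over all subsequential limits. It cancels in the ratios $\lambda_j/\lambda_1$. So all limits of the ratios coincide, and the whole sequence converges.

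In any limit we also have $s(X)=\Sigma\,s'(\Sigma X)$, where $s'$ is the function $s$ of the configuration $y'=\zeta^2/4$. Thus $2s(X)V\lambda_j$ converges to $s'(\Sigma X)\zeta_j$. Since $s'(X)\to1$ almost surely as $X\to\infty$, the second claim follows.
\end{proof}

With $\mu_a=2\Sigma x_a$, the group integral in Eq.~\eqref{LSlaw} is proportional to
\begin{equation}
 \frac{\det\big[\mu_a^{b-1}I_{b-1}(\mu_a)\big]_{1\leq a,b\leq n}}{\prod_{a<b}(\mu_b^2-\mu_a^2)} .
\end{equation}
This is the microscopic determinant which Ref.~\cite{Kie} rewrites as a Pfaffian. Bosonic flavors can be added as well. For $0\leq x'_b\leq x''_b$ the ratio $\prod_bf(x'_b)/f(x''_b)$ is bounded by one. So its average under $\PP_\bx$ converges to the average in the limit law of Theorem~\ref{main}(iii). Given $\Sigma$, this is the partially quenched partition function of the chiral unitary ensemble.

\section{Remarks and conclusions}\label{sec7}

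We have shown that a chiral band matrix of fixed width, with at least two dynamical flavors, has the microscopic spectrum of chiral random matrix theory in every dimension $d\geq3$. The theorem has the form of the Shuryak--Verbaarschot conjecture. At every band width, a nonzero condensate implies Bessel statistics, and a vanishing condensate implies that there are no eigenvalues of order $1/V$. For $w^2>ng_d$ only the first case occurs.

The proof also controls the eigenvectors. The bound $\E_x\Omega^\pm(x)\leq C\delta$ in Lemma~\ref{flat} uses only that the symbol of $K^\circ$ is even, nonnegative and zero at $p=0$. Taking it to be supported on one pair $\pm p$ in Eq.~\eqref{Omega}, we find
\begin{equation}
 \E_x\sum_{jk}\omega_j\omega_k\,|o^\pm_{jk}(p)|^2\leq\frac{C}{V\eps(p)},\qquad p\neq0 .
\end{equation}
For $w^2>ng_d$, the lowest eigenvectors are therefore equidistributed over the torus. Their overlaps with any fixed nonconstant macroscopic Fourier mode are $O(L^{1-d/2})$ in probability.

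Three restrictions remain. First, we have not shown that $\Sigma$ is deterministic or independent of the subsequence. By Eq.~\eqref{Mlimit}, this is the question of whether the magnetization of the spin system \eqref{spin} has a unique length. Our bounds confine $\Sigma^2$ to an interval of length $ng_d/w^2$.

Second, the fermion determinant is essential. It supplies the positive dual measure and the sign in Lemma~\ref{gauss}. The quenched band matrix of fixed width is not covered.

Third, we used that the variances are positive at every distance, although they decay exponentially. A gauge theory with nearest-neighbor hopping has no entries at distance $r$ in which to integrate by parts. It would need a different derivation of Proposition~\ref{loop}. Once that proposition and the bounds of Lemma~\ref{apriori}(b,c) are available, the argument of Sec.~\ref{sec5} applies without change.

\end{document}
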